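\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}

\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{problem}[dfn]{Problem}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cS{{\mathcal S}}
\def\Ga{\Gamma}
\def\hd{\operatorname{hd}}
\def\Tor{\operatorname{Tor}}
\def\Ext{\operatorname{Ext}}
\newcommand{\bt}[1]{b^{(2)}_{#1}}

\begin{document}

\title{Coherence of Coxeter groups and special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Coxeter groups are coherent: the condition is that the normalizers of the finite standard parabolic subgroups have zero second $L^2$-Betti number. For right-angled groups this reduces to counting cliques in the defining graph. We prove an analogous criterion for compact special cube complexes of any dimension. We also classify, up to finite index, the coherent cubulated hyperbolic groups; they have virtual cohomological dimension at most $3$.
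\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{coherent} when all of its finitely generated subgroups admit finite presentations. Our subject is the following problem; see \cite{JW, Wise} for background.

\begin{problem}\label{problem}
Determine which finitely generated Coxeter groups are coherent.
\end{problem}

Both behaviours occur. Reflection groups of $3$-dimensional orbifolds are coherent by Scott's theorem \cite{Scott}, while the reflection group of the right-angled $120$-cell is not \cite{BM}. For two-dimensional Coxeter groups an answer was conjectured by Jankiewicz and Wise \cite{JW} and recently confirmed by Fisher, Linton and S\'anchez-Peralta \cite{FLS}. They prove that a finitely generated virtually RFRS group of rational cohomological dimension at most $2$ is coherent if and only if its second $L^2$-Betti number $\bt2$ vanishes.

In higher dimensions this criterion fails. All $L^2$-Betti numbers of $F_2\times F_2\times\Z$ vanish. So do those of the reflection subgroup of $O(5,1;\Z)$, which is noncoherent even though its proper standard parabolic subgroups are all virtually abelian. In the second example the obstruction lies in the centralizer of a reflection. Our main result says that, in all dimensions, it is enough to examine subgroups of this kind.

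\begin{thm}\label{thm:main}
Let $(W,S)$ be a Coxeter system with $S$ finite. Then $W$ is coherent if and only if
$$
\bt2\big(N_W(W_T)\big)=0
$$
for every subset $T\subset S$, the empty one included, which generates a finite subgroup $W_T$.
\end{thm}

In the right-angled case the answer can be read off the graph. For a finite simplicial graph $\Delta$ with $f_j$ complete subgraphs on $j$ vertices, set
$$
\kappa(\Delta)=1-\frac{f_1}{2}+\frac{f_2}{4}-\frac{f_3}{8}+\cdots .
$$

\begin{thm}\label{thm:racg}
A finitely generated right-angled Coxeter group is coherent if and only if $\kappa(\Delta)\le 0$ for every induced subgraph $\Delta$ of its defining graph which is not complete.
\end{thm}

The same proof applies to the special cube complexes of Haglund and Wise \cite{HW1}.

\begin{thm}\label{thm:cube}
Let $\Ga$ be the fundamental group of a compact virtually special cube complex with universal cover $X$. Then $\Ga$ is coherent if and only if, for every (possibly empty) set of pairwise crossing hyperplanes of $X$, the common stabilizer of these hyperplanes has $\bt2=0$.
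\end{thm}

For hyperbolic groups we obtain a structure theorem.

\begin{thm}\label{thm:hyp}
Let $\Ga$ be an infinite hyperbolic group acting geometrically on a CAT(0) cube complex. Then $\Ga$ is coherent if and only if it has a finite index subgroup of the form
$$
(P_1*\dots*P_r*F)\rtimes\Z ,
$$
where $r\ge 0$, the $P_i$ are closed surface groups and $F$ is free, possibly of infinite rank. In particular, if $\Ga$ has virtual cohomological dimension at least $4$, then it is noncoherent.
\end{thm}

Thus a closed aspherical manifold of dimension $\ge4$ whose fundamental group is hyperbolic and cubulated has noncoherent fundamental group. This covers the Gromov--Thurston manifolds cubulated by Giralt \cite{Giralt}.

Our obstruction to coherence resembles the one in Kapovich's proof of noncoherence for arithmetic lattices \cite{Kap}. He glues virtually fibered $3$-manifold groups, using involutions, and takes the subgroup generated by the fibers. This subgroup is finitely generated and normal with infinite cyclic quotient, and its second homology has infinite rank. We show that this mechanism, with $L^2$-homology in place of ordinary homology, accounts for \emph{all} noncoherence in the groups above. Every finitely generated subgroup which is not virtually free maps virtually onto $\Z$ with a kernel that is a free product of finitely many finitely generated ``fibers'' and a free group (Section \ref{sec:fibers}). If $\bt2>0$, one of the fibers has infinite $\bt2$. If $\bt2$ vanishes on all subgroups, the fibers have smaller dimension, and coherence follows by induction. It then remains to decide when $\bt2$ vanishes on all subgroups. This is done by a combination theorem (Section \ref{sec:comb}), which reduces the question to the stabilizers of walls.

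\medskip
{\bf Historical Remarks.} Coherent right-angled Artin groups were classified by Droms \cite{Droms}. McCammond and Wise \cite{MW} proved coherence of Coxeter groups with large exponents. Fibrations were used to prove noncoherence of reflection groups and other lattices in \cite{BM, KPV, Kap}, and of many two-dimensional Coxeter groups in \cite{JW}. In the opposite direction, free-by-cyclic groups are coherent by Feighn and Handel \cite{FH}. Vanishing of $\bt2$ was used to prove coherence of two-dimensional groups by Kielak and Linton \cite{KL}, Jaikin-Zapirain and Linton \cite{JL} and Fisher \cite{Fisher2}.

The closest earlier work is \cite{FLS}. The principle that positive $\bt2$ obstructs coherence of an RFRS group, whether or not the group fibers, is due to its authors, and Theorem \ref{thm:V} below is theirs in dimension $2$. Our fibrations come from Kielak's theorem \cite{Kielak}. Lowering the dimension by means of Novikov rings is an idea of Fisher \cite{Fisher2}, extended to nilpotent quotients by Fisher and Klinge \cite{FK}.

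\section{$L^2$-Betti numbers of subgroups}\label{sec:prelim}

Throughout, $A$ is a nontrivial finitely generated right-angled Artin group. We identify $A$ with the vertex set of the universal cover of its Salvetti complex. For a standard generator $s$, let $L_s$ be the subgroup generated by the other standard generators commuting with $s$. The hyperplane dual to the edge $(g,gs)$ has \emph{label} $s$, is co-oriented by this edge, and is identified with the coset $gL_s$. Distinct hyperplanes with the same label are disjoint, so any set of them is dual to a tree. If $s$ occurs in a cyclically reduced conjugate of $g$, then $g$ acts hyperbolically on the tree dual to all hyperplanes labelled $s$.

Homological dimension $\hd$ and the finiteness properties $FP_n$, $FP$ are taken over $\Q$. For a group of type $FP$, homological and cohomological dimension agree.

Let $D$ be the Linnell skew field of $\Q A$. For $H<A$, let $D(H)\subset D$ be the skew field generated by $\Q H$. We use the following standard facts, see \cite[Chapter 10]{Luck} and \cite{Kielak}; the last one follows from Hughes' uniqueness theorem \cite{Hughes}.

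\begin{enumerate}
\item[(D1)] $\bt{k}(H)=\dim_{D(H)}H_k(H;D(H))=\dim_D H_k(H;D)$.
\item[(D2)] The multiplication map $D(H)\otimes_{\Q H}\Q A\to D$ is injective.
\item[(D3)] For every bi-invariant order on $A$, the inclusion of $\Q A$ in the Malcev--Neumann skew field $\Q((A))$ of series with well-ordered support extends to $D$.
\end{enumerate}

The next lemma is well known.

\begin{lem}\label{lem:torus}
Suppose that $N\triangleleft H<A$ and $H/N\cong\Z$. If $\bt{k}(N)<\infty$, then $\bt{k}(H)=0$.
\end{lem}
\begin{proof}
By (D2), $D(N)$ and $H$ generate a skew Laurent polynomial ring $\Lambda=D(N)[t^{\pm1}]\subset D$. This is an Ore domain, so $D$ is flat over it. The $\Lambda$-module $H_k(H;\Lambda)=H_k(N;D(N))$ has finite dimension over $D(N)$, hence is torsion. Therefore $H_k(H;D)=D\otimes_\Lambda H_k(H;\Lambda)=0$.
\end{proof}

\begin{dfn}
A subgroup $G<A$ has \emph{property} (V) if $\bt2(H)=0$ for every subgroup $H<G$.
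\end{dfn}

Homology commutes with directed unions, so it suffices to test finitely generated subgroups $H$. Lemma \ref{lem:torus} and multiplicativity of $L^2$-Betti numbers then give

\begin{cor}\label{cor:ext}
If $K\triangleleft G<A$, the quotient $G/K$ is abelian and $K$ has \textup{(V)}, then $G$ has \textup{(V)}. \qed
\end{cor}

A hyperplane \emph{cuts} a subgroup $G<A$ if it separates two elements of $G$. If $\cS$ is a $G$-invariant set of hyperplanes, we put
$$
G(\cS)=\{g\in G:\ \text{no member of $\cS$ separates $g$ from $1$}\}.
$$
This is the stabilizer in $G$ of the complementary region of $\cS$ containing $1$.

\begin{lem}\label{lem:MV}
Let $G<A$ and $k\ge1$. Suppose that $\bt{k}$ vanishes for every subgroup of $G$ which stabilizes a hyperplane cutting $G$. Then for every $H<G$:

1. $\bt{k+1}(H)=0$.

2. $\bt{k}(H(\cS))\le \bt{k}(H)$ for every $H$-invariant set of hyperplanes $\cS$.
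\end{lem}
\begin{proof}
Consider the tree dual to an $H$-invariant set of hyperplanes which cut $G$ and have a common label. The edge stabilizers have $H_k(\,\cdot\,;D)=0$. By the Mayer--Vietoris sequence, the map
$$
\bigoplus_v H_j(H_v;D)\to H_j(H;D),
$$
where $v$ runs over representatives of the vertex orbits, is surjective for $j=k+1$ and injective for $j=k$.

Hyperplanes which do not cut $G$ have no effect on $H(\cS)$. Thus Part 2 follows from injectivity, treating one label at a time.

For Part 1, let $T_s$ be the tree dual to all hyperplanes labelled $s$ which cut $G$. Applying surjectivity to each $T_s$ in turn, we see that $H_{k+1}(H;D)$ is spanned by classes coming from subgroups which fix a vertex in every $T_s$. Such subgroups are trivial. Indeed, a nontrivial $g\in G$ has an axis in the tree dual to all hyperplanes with some label $s$. Each hyperplane on this axis separates two powers of $g$, so $g$ is hyperbolic on $T_s$.
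\end{proof}

By induction on $k$ we obtain

\begin{cor}\label{cor:higher}
If $G$ has \textup{(V)}, then $\bt{k}(H)=0$ for all $H<G$ and all $k\ge2$. \qed
\end{cor}

\section{Virtual fibration theorem}\label{sec:vf}

Let $N$ be a normal subgroup of a group $B$, and suppose that $B/N$ is equipped with a bi-invariant order. Write $R(B,N)$ for the ring of formal sums $\sum_{g\in B}a_g g$, $a_g\in\Q$, whose support meets each coset of $N$ in a finite set and has well-ordered image in $B/N$. When $B/N\cong\Z$, the two orders on $\Z$ give the two \emph{Novikov rings}.

\begin{thm}\label{thm:kielak}
Let $M_1,\dots,M_l$ be $\Q A$-modules. Suppose that $M_i$ is of type $FP_{n_i}$ and $\Tor_j^{\Q A}(D,M_i)=0$ for $j\le n_i$. Then there are a finite index subgroup $A'<A$ and an epimorphism $\psi:A'\to\Z$ such that, for each $i$:

1. $\Tor_j^{\Q A'}(R,M_i)=0$ for $j\le n_i$ and both Novikov rings $R$ of $\psi$.

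2. $M_i$ is of type $FP_{n_i}$ over $\Q[\ker\psi]$.
\end{thm}

Here $FP_0$ means finitely generated. The group $A$ is virtually RFRS by Agol \cite{Agol1}, and Part 1 is Kielak's theorem \cite[Theorem 5.2]{Kielak} applied to a direct sum of suitably shifted free resolutions of the $M_i$. Part 2 follows from Part 1 by the theorems of Sikorav and Bieri--Renz \cite{BR}; see \cite{Fisher1} for the versions for modules over $\Q A'$.

\begin{lem}\label{lem:drop}
Let $B$, $N$ be as above and let $G<B$ satisfy $\hd G\le m$. If $H_m(G;V)=0$ for every right $R(B,N)$-module $V$, then $\hd(G\cap N)<m$.
\end{lem}
\begin{proof}
Set $K=G\cap N$ and let $U$ be a right $\Q K$-module. Put $U'=U\otimes_{\Q K}\Q N$. Then
$$
U\otimes_{\Q K}\Q G\ \subset\ U'\otimes_{\Q N}\Q B=\bigoplus_{Ng\in B/N}U'g\ \subset\ V,
$$
where $V$ consists of the elements of $\prod U'g$ with well-ordered support in $B/N$. This is an $R(B,N)$-module. The functor $H_m(G;\,\cdot\,)$ is left exact since $\hd G\le m$. By Shapiro's lemma, $H_m(K;U)$ embeds in $H_m(G;V)=0$.
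\end{proof}

\section{Fibers of finitely generated subgroups}\label{sec:fibers}

A group with $\bt1>0$ has no virtual fibration. We get around this by fibering relative to a free subgroup which carries all of $\bt1$.

Let $H<A$ be given with a finite generating set, and let $I_H\subset\Q H$ be the augmentation ideal. The elements $x-1$, where $x$ is a generator, span the vector space $D\otimes_{\Q H}I_H$. Choose a basis among them and call the corresponding generators \emph{basic}. For basic $x$, the elements $x-1$ freely generate a submodule $\Phi\subset I_H$. Define
$$
M_H=I_H/\Phi .
$$
This module is finitely generated. Since $D\otimes\Phi\to D\otimes I_H$ is an isomorphism,
\begin{equation}\label{eq:tor}
D\otimes_{\Q H}M_H=0,\qquad \Tor_j^{\Q H}(D,M_H)\cong H_{j+1}(H;D)\quad (j\ge1).
\end{equation}
For a subgroup $K<H$, the modules $\Phi$ and $\Q H$ are free over $\Q K$. Hence for $j\ge1$ there are natural maps
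\begin{equation}\label{eq:maps}
H_{j+1}(K;V)\hookrightarrow\Tor_j^{\Q K}(V,M_H),\qquad
\Ext^j_{\Q K}(M_H,V)\twoheadrightarrow H^{j+1}(K;V).
\end{equation}

Let $Y$ be the Cayley graph of $H$. An edge is \emph{basic} if it is labelled by a basic generator. The module $M_H$ is the reduced $0$-th homology of the subgraph formed by all vertices and all basic edges. The $1$-cycles of $Y$ map to zero in $I_H$, so the choice of basic generators implies:

\smallskip
$(*)$ \emph{If a linear combination of $1$-cycles in $D\otimes_{\Q H}C_1(Y)$ has all its non-basic coordinates equal to zero, then it is zero.}
\smallskip

In particular the basic edges form a forest. If $M_H=0$, this forest is a tree and $H$ is free.

\begin{prop}\label{prop:fibers}
Let $H'<H$ have finite index and let $\psi:H'\to\Z$ be an epimorphism with kernel $K$. Suppose that $M_H$ is finitely generated over $\Q K$. Then:

1. $K=P_1*\dots*P_r*F$, where $F$ is free and the groups $P_i$ are finitely generated and one-ended. The normalizer of $P_i$ in $H'$ is isomorphic to $P_i\rtimes\Z$.

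2. If $K$ is coherent, then $H$ is finitely presented.

3. If $M_H$ is of type $FP_n$ over $\Q K$, then each $P_i$ is of type $FP_{n+1}$.
\end{prop}

We refer to the groups $P_i$ as the \emph{fibers}.

\begin{proof}
Choose an integer-valued height on the edges of $Y$ with $h(ge)=\psi(g)+h(e)$ for $g\in H'$. There are finitely many $K$-orbits of edges of each height. Let $Y[a,b]$ consist of all vertices, all basic edges, and the non-basic edges with height in $[a,b]$. The module $M_H$ is spanned by the boundaries of the non-basic edges. By assumption finitely many $K$-orbits of them suffice. Hence there is $c$ such that $Y[a,b]$ is connected whenever $b-a\ge c$.

Fix such $a,b$. We claim that only finitely many $K$-orbits of edges of $Y[a,b]$ lie on embedded circuits. Let $Z$ be the span of the $1$-cycles of $Y[a,b]$ in $D(K)\otimes_{\Q K}C_1(Y)$. The latter space has one coordinate for each $K$-orbit of edges, and it embeds in $D\otimes_{\Q H}C_1(Y)$ by (D2). By $(*)$, an element of $Z$ is determined by its coordinates on the finitely many orbits of non-basic edges of $Y[a,b]$. Thus $Z$ is spanned by finitely many cycles. Every cycle of $Y[a,b]$ is supported on the orbits which meet these, and the claim follows.

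Call the components of the union of all embedded circuits of $Y[a,b]$ its \emph{blocks}. There are finitely many $K$-orbits of blocks, and the stabilizer of a block acts on it freely and cocompactly.

Part 1. Collapsing each block to a point turns $Y[a,b]$ into a tree on which $K$ acts with trivial edge stabilizers. So $K$ is a free product of a free group and finitely many finitely generated groups. The theorems of Grushko and Stallings give the stated decomposition. The conjugates of the $P_i$ are the maximal finitely generated one-ended subgroups of $K$. Hence $H'$ permutes their finitely many $K$-conjugacy classes, and $P_i$ is normalized by an element outside $K$. Since $P_i$ is its own normalizer in $K$, its normalizer in $H'$ is $P_i\rtimes\Z$.

Part 2. The stabilizers of the blocks of $Y[0,c+1]$ are finitely presented. So $\pi_1(Y[0,c+1])$ is normally generated by finitely many $K$-orbits of loops. For $b-a\ge c$ we have
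$$
Y[a,b+1]=Y[a,b]\cup Y[b-c,b+1],
$$
and the two graphs on the right intersect in the connected graph $Y[b-c,b]$. The second graph is an $H'$-translate of $Y[0,c+1]$. By van Kampen's theorem and induction, the $H'$-orbits of our loops normally generate $\pi_1(Y)$. Therefore $H'$ and $H$ are finitely presented.

Part 3. We use the Bieri--Eckmann criterion \cite[Theorem 1.3]{Bieri}: a module $M$ is of type $FP_n$ if and only if $\varinjlim\Ext^j(M,V_\alpha)=0$ for all $j\le n$ and all direct systems with $\varinjlim V_\alpha=0$. Take such a system of $\Q P_i$-modules, and regard them as $\Q K$-modules through the retraction $K\to P_i$. For $1\le j\le n$, \eqref{eq:maps} shows that $H^{j+1}(P_i;V_\alpha)$ is a natural quotient of $\Ext^j_{\Q K}(M_H,V_\alpha)$, so its limit is zero. The limits of $H^0$ and $H^1$ vanish since $P_i$ is finitely generated.
\end{proof}

\begin{prop}\label{prop:exists}
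Let $G,H<A$ be finitely generated groups which are not free. There are a finite index subgroup $A'<A$ and an epimorphism $\psi:A'\to\Z$ such that:

1. The restrictions of $\psi$ to $G\cap A'$ and to $H\cap A'$ are nonzero and, after rescaling, satisfy the hypothesis of Proposition \ref{prop:fibers}.

2. If $G$ is of type $FP$ and has \textup{(V)}, then its fibers are of type $FP$ and have homological dimension less than $\hd G$.
\end{prop}
\begin{proof}
Apply Theorem \ref{thm:kielak} to the modules induced to $A$ from $M_G$ and $M_H$. By \eqref{eq:tor} we may take $n_1=n_2=0$. In the situation of Part 2, \eqref{eq:tor} and Corollary \ref{cor:higher} allow us to take $n_1=m:=\hd G$ instead.

Put $N=\ker\psi$, $G'=G\cap A'$ and $K=G\cap N$. The module $\Q A'\otimes_{\Q G'}M_G$ is a direct summand of $\Q A\otimes_{\Q G}M_G$ over $\Q A'$, so it is of type $FP_{n_1}$ over $\Q N$. We have $M_G\neq0$ since $G$ is not free. If $\psi$ vanished on $G'$, this module would be a direct sum of infinitely many nonzero $\Q N$-modules, one for each value of $\psi$. Hence $\psi|G'\ne0$. Next, $\Q N\otimes_{\Q K}M_G$ is a direct summand of the same module over $\Q N$. Since $\Q N$ is free over $\Q K$, it follows that $M_G$ is of type $FP_{n_1}$ over $\Q K$. The same argument applies to $H$. This proves Part 1.

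In Part 2 the fibers are of type $FP_{m+1}$ and have cohomological dimension at most $m$, so they are of type $FP$. We have $m\ge2$, because torsion-free groups of rational cohomological dimension at most $1$ are free. Let $R$ be a Novikov ring of $\psi$. Then $\Tor_j^{\Q G'}(R,M_G)=0$ for $j\le m$. A non-negatively graded complex of free $R$-modules which is exact in degrees $\le m$ is split in those degrees. Hence $\Tor_{m-1}^{\Q G'}(V,M_G)=0$ for every right $R$-module $V$. By \eqref{eq:maps}, $H_m(G';V)=0$, and Lemma \ref{lem:drop} gives $\hd K<m$.
\end{proof}

\begin{thm}\label{thm:V}
Let $G<A$.

1. If $G$ does not have \textup{(V)}, then it contains a subgroup $P\rtimes\Z$ with $P$ finitely generated and $\bt2(P)=\infty$. In particular, $G$ is noncoherent.

2. If $G$ is of type $FP$ and has \textup{(V)}, then $G$ is coherent.
\end{thm}
\begin{proof}
Part 1. Take a finitely generated $H<G$ with $\bt2(H)>0$. It is not free, so Propositions \ref{prop:exists} and \ref{prop:fibers} give a finite index subgroup $K\rtimes\Z$ with $K=P_1*\dots*P_r*F$. By Lemma \ref{lem:torus},
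$$
\sum_{i=1}^r\bt2(P_i)=\bt2(K)=\infty .
$$
Thus some fiber $P$ has $\bt2(P)=\infty$, and it cannot be finitely presented.

Part 2. We use induction on $\hd G$. Free groups are coherent, so assume that $G$ is not free. Let $H<G$ be finitely generated and not free, and choose $\psi$ by Proposition \ref{prop:exists}. The fibers of $G$ are coherent by induction. Free products of coherent groups are coherent, so $G\cap\ker\psi$ is coherent, and so is its subgroup $H\cap\ker\psi$. By Part 2 of Proposition \ref{prop:fibers}, $H$ is finitely presented.
\end{proof}

\section{Separating hyperplanes in ordered quotients}\label{sec:sep}

The homomorphism $\psi$ of Theorem \ref{thm:kielak} need not be related to the hyperplanes. In this section we lower the dimension in a second way, using only intersection numbers with hyperplanes.

For $g\in A$, let $c(g)\in\bigoplus_s\Z[A/L_s]$ be the signed sum of the hyperplanes separating $1$ from $g$. Then $c(gh)=c(g)+g\,c(h)$. Define normal subgroups $N_i\triangleleft A$ as follows. Set $N_0=A$. Given $N_i$, put $E_i=\bigoplus_s\Z[A/N_iL_s]$, let $c_i(g)$ be the image of $c(g)$ in $E_i$, and let $N_{i+1}$ be the kernel of the homomorphism
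$$
A\to E_i\rtimes A/N_i,\qquad g\mapsto (c_i(g),\,gN_i).
$$
In other words, $N_{i+1}$ consists of the elements of $N_i$ having zero intersection number with every $N_i$-orbit of hyperplanes.

\begin{lem}\label{lem:chain}
1. $\bigcap_iN_i=\{1\}$.

2. The groups $A/N_i$ have bi-invariant orders for which the projections $A/N_{i+1}\to A/N_i$ are monotone.
\end{lem}
\begin{proof}
Part 1. Let $L$ be a subgroup generated by a (possibly empty) set of standard generators. We show by induction on $i$ that an element $g\in N_iL$ of word length at most $i$ belongs to $L$. This is clear for $i=0$. Suppose that a shortest word for $g$ involves a generator $s\notin L$. The component of $c_{i-1}(g)$ in $\Z[A/N_{i-1}L_s]$ is zero, so the contributions of two occurrences of $s$ cancel. They bound a subword $s^{\pm1}ws^{\mp1}$. Since $s$ centralizes $L_s$, cancellation means that $w\in N_{i-1}L_s$. By induction $w\in L_s$, so the word can be shortened, a contradiction. Now take $L=\{1\}$.

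Part 2. Let $\rho:A\to L_s$ be the retraction which kills the standard generators outside $L_s$. We first check that $\rho(N_i)\subset N_i$. Assume this for some $i$. Since $\rho(L_u)\subset L_u$ for every generator $u$, we can define an endomorphism of $E_i$ by sending $gN_iL_u$ to $\rho(g)N_iL_u$ if $\rho(u)=u$, and to $0$ otherwise. It takes $c_i(g)$ to $c_i(\rho(g))$, as one checks on generators. Hence $\rho(N_{i+1})\subset N_{i+1}$.

Suppose that $A/N_i$ has been ordered. The map $gN_iL_s\mapsto g\rho(g)^{-1}N_i$ embeds $A/N_iL_s$ in $A/N_i$. It turns left multiplication by $h$ into the increasing map $x\mapsto hx\rho(h)^{-1}$. So the basis of $E_i$ has an $A$-invariant order. Order $E_i$ by the sign of the leading coefficient. Order $E_i\rtimes A/N_i$ lexicographically, comparing the second coordinates first, and restrict this order to $A/N_{i+1}$.
\end{proof}

\begin{prop}\label{prop:drop}
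Let $G<A$ be of type $FP$, with $\hd G=m$ and $\bt{m}(G)=0$. Then $\hd(G\cap N_i)<m$ for some $i$.
\end{prop}
\begin{proof}
Lemma \ref{lem:chain} gives a bi-invariant order on $A$, and the rings $R_i=R(A,N_i)$ form an increasing sequence of subrings of $\Q((A))$. Their union is a skew field, by the following argument (compare \cite{EL}). Let $0\ne x\in R_i$ and let $g$ be the least element of its support. For large $j$, no other element of the support lies in $gN_j$. Then $x=\lambda g(1-y)$, where $\lambda\in\Q^\times$ and $y\in R_j$ is supported on positive cosets of $N_j$. By Neumann's lemma $\sum_{k\ge0}y^k$ converges in $R_j$, so $x$ is invertible there. By (D3) we may therefore regard $D$ as a subring of $\bigcup_iR_i$.

Let $C_*$ be a resolution of $\Q$ of length $m$ by finitely generated projective $\Q G$-modules. The differential $D\otimes C_m\to D\otimes C_{m-1}$ is injective, so it has a left inverse. The inverse involves finitely many elements of $D$ and hence is defined over some $R_i$. Thus $H_m(G;V)=0$ for all right $R_i$-modules $V$, and Lemma \ref{lem:drop} applies.
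\end{proof}

\section{A combination theorem}\label{sec:comb}

\begin{dfn}
A \emph{descendant} of $G<A$ is a group obtained from $G$ by a finite, possibly empty, sequence of operations of two kinds: passing to a finite index subgroup, and passing from $B$ to $B(\cS)$ for a $B$-invariant set of hyperplanes $\cS$. We call $G$ \emph{tame} if all its descendants are of type $FP$.
\end{dfn}

\begin{thm}\label{thm:comb}
Let $G<A$ be tame. Suppose that $\bt2(G)=0$ and that the stabilizer in $G$ of each hyperplane cutting $G$ has \textup{(V)}. Then $G$ has \textup{(V)}.
\end{thm}
\begin{proof}
By Part 2 of Lemma \ref{lem:MV}, every descendant of $G$ satisfies the same hypotheses as $G$. We use induction on $m=\hd G$; there is nothing to prove if $m\le1$.

Let $m\ge2$. Then $\bt{m}(G)=0$. For $m=2$ this is assumed, and for $m\ge3$ it follows from Corollary \ref{cor:higher} and Part 1 of Lemma \ref{lem:MV}. By Proposition \ref{prop:drop} there is $i$ with $\hd(G\cap N_i)<m$. We prove the following by downward induction on $j\le i$:

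\smallskip
\emph{Every descendant of $G$ contained in $N_j$ has} (V).
\smallskip

For $j=i$ this is the inductive hypothesis on $m$, and for $j=0$ it implies the theorem. Assume the statement for $j+1$, and let $B<N_j$ be a descendant.

Since $B$ is finitely generated, the hyperplanes cutting $B$ form finitely many $B$-orbits $O_1,\dots,O_p$. For $g\in A$, let $\chi_a(g)$ be the signed number of members of $O_a$ separating $1$ from $g$. Then $\chi_a(bg)=\chi_a(b)+\chi_a(g)$ for $b\in B$. Let $K$ be the kernel of the homomorphism
$$
(\chi_1,\dots,\chi_p):B\to\Z^p .
$$
Each $N_j$-orbit of hyperplanes is a union of $B$-orbits, so $K<N_{j+1}$.

The members of $O_a$ are disjoint. Hence, for $J\in O_a$, the function $\chi_a$ takes a single value $\ell(J)$ on the initial vertices of the edges dual to $J$. We have $\ell(bJ)=\chi_a(b)+\ell(J)$. For an integer $n\ge1$, set
\begin{align*}
B_n&=\{b\in B:\ \chi_a(b)\equiv0 \ \mathrm{mod}\ 2n\ \text{ for all } a\},\\
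\cS_n&=\{J\in O_1\cup\dots\cup O_p:\ \ell(J)\equiv n\ \mathrm{mod}\ 2n\}.
\end{align*}
The set $\cS_n$ is $B_n$-invariant, so $B_n(\cS_n)$ is a descendant of $G$.

If $b\in B_n(\cS_n)$, a shortest edge path from $1$ to $b$ crosses no hyperplane $J$ with $\ell(J)=\pm n$. Hence $|\chi_a(b)|\le n$, which forces $\chi_a(b)=0$ for all $a$. Thus $B_n(\cS_n)<K<N_{j+1}$, and $B_n(\cS_n)$ has (V).

On the other hand, a given element of $K$ is separated from $1$ by finitely many hyperplanes, so it belongs to $B_n(\cS_n)$ for all large $n$. Therefore every finitely generated subgroup of $K$ has (V), and so does $K$. By Corollary \ref{cor:ext}, $B$ has (V).
\end{proof}

\section{Proof of the coherence criteria}\label{sec:final}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cube}]
Coherence and the vanishing of $\bt2$ are commensurability invariants. We treat the two theorems together.

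In the Coxeter case, let $X$ be the Davis complex with its CAT(0) metric \cite{Davis}. Its \emph{walls} are the fixed sets of reflections. In the cubical case the walls of $X$ are its hyperplanes. In both cases the walls form a locally finite family, and each bounds two closed half-spaces. Walls and half-spaces are convex subcomplexes of the barycentric subdivision. A \emph{room} is a component of the complement of all the walls.

By Haglund and Wise \cite{HW1, HW2}, the group in question has a torsion-free finite index subgroup, which we now call $\Ga$, acting specially on the cube complex dual to the walls. So $\Ga$ embeds in some $A$, and this cube complex embeds equivariantly as a convex subcomplex of the cube complex of $A$. Rooms thereby become elements of $A$ and walls become hyperplanes. The hyperplanes separating two rooms are exactly the walls separating them.

For a set $\Sigma$ of walls with a common point, let $X_\Sigma$ be their intersection and $\Ga_\Sigma$ their common stabilizer in $\Ga$. We allow $\Sigma=\emptyset$, in which case $X_\Sigma=X$. By local finiteness, $\Ga_\Sigma$ acts cocompactly on $X_\Sigma$, and $|\Sigma|$ is bounded.

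In the Coxeter case, the pointwise stabilizer of $X_\Sigma$ is a finite parabolic subgroup whose fixed set is $X_\Sigma$. Its normalizer acts properly on $X_\Sigma$ and so contains $\Ga_\Sigma$ with finite index. All finite parabolic subgroups arise in this way. Hence both theorems assert that $\Ga$ is coherent if and only if $\bt2(\Ga_\Sigma)=0$ for all $\Sigma$. Necessity is Part 1 of Theorem \ref{thm:V}.

For sufficiency we prove that $\Ga_\Sigma$ has (V), by downward induction on $|\Sigma|$. Pick $x\in X_\Sigma$ and a room $o$ whose closure contains $x$. After conjugating in $A$ we may assume that $o$ corresponds to $1$.

We first check that $\Ga_\Sigma$ is tame. Suppose that a descendant $B$ acts cocompactly on a convex subcomplex $Z\ni x$, as $\Ga_\Sigma$ does. Then so do its finite index subgroups. Let $\cS$ be a $B$-invariant set of hyperplanes; we may discard those which are not walls. For each wall in $\cS$ choose the closed half-space containing $o$, and let $U$ be the intersection of these half-spaces. The stabilizer in $B$ of this choice is $B(\cS)$. Only finitely many walls meet a given ball, so only finitely many cosets $bB(\cS)$ have $bU$ meeting that ball. Consequently $B(\cS)$ acts cocompactly on the convex subcomplex $Z\cap U\ni x$. Thus each descendant acts freely and cocompactly on a contractible complex.

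Next, let $J$ be a hyperplane cutting $\Ga_\Sigma$. It is a wall separating rooms $go$ and $g'o$ with $g,g'\in\Ga_\Sigma$. It therefore meets the geodesic from $gx$ to $g'x$, which lies in $X_\Sigma$. Moreover $J\notin\Sigma$, since $\Ga_\Sigma$ preserves both sides of each wall in $\Sigma$. The stabilizer of $J$ in $\Ga_\Sigma$ is $\Ga_{\Sigma\cup\{J\}}$, which has (V) by induction.

By Theorem \ref{thm:comb}, $\Ga_\Sigma$ has (V). In particular $\Ga$ has (V), and it is coherent by Part 2 of Theorem \ref{thm:V}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:racg}]
The number $\kappa(\Delta)$ is the Euler characteristic of the right-angled Coxeter group $W_\Delta$, see \cite{Davis}. If $\Delta$ is not complete, then $W_\Delta$ is infinite and
\begin{equation}\label{eq:euler}
\kappa(\Delta)=-\bt1(W_\Delta)+\bt2(W_\Delta)-\bt3(W_\Delta)+\cdots .
\end{equation}
If $W_\Delta$ is coherent, all terms but the first vanish by Theorem \ref{thm:V} and Corollary \ref{cor:higher}. This proves necessity.

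Conversely, suppose that the group is noncoherent. Let $\Delta$ be a minimal induced subgraph for which $W=W_\Delta$ is noncoherent. We will show that $\kappa(\Delta)>0$.

The stabilizer of a wall is the centralizer of the corresponding reflection. It contains, with index $2$, a conjugate of the subgroup generated by the link of a vertex of $\Delta$. So it is coherent by minimality. By Theorem \ref{thm:V}, $\bt2$ vanishes on all subgroups of wall stabilizers. Theorem \ref{thm:main} now gives $\bt2(W)>0$, while Corollary \ref{cor:higher} and Lemma \ref{lem:MV} give $\bt{k}(W)=0$ for $k\ge3$. In view of \eqref{eq:euler}, it remains to prove that $\bt1(W)=0$.

By Theorem \ref{thm:V}, the commutator subgroup of $W$ contains a noncoherent group $Q=P\rtimes\Z$ with $P$ finitely generated and infinite. The group $Q$ is one-ended, and $\bt1(Q)=0$ by Lemma \ref{lem:torus}. Regard $W$ as the vertex set of its CAT(0) cube complex. Call a wall \emph{large} if each of its sides contains infinitely many elements of $Q$. We make three observations.

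(a) A large wall has infinite stabilizer in $Q$. Otherwise it would separate the endpoints of only finitely many edges of a Cayley graph of $Q$, and $Q$ would have more than one end.

(b) A wall which separates two large walls is large.

(c) For each vertex $s$ of $\Delta$, there is a large wall $J_s$ in the orbit of the wall of $s$. Indeed, in the tree dual to this orbit the vertex stabilizers are conjugate to $W_{\Delta-s}$, hence coherent. So $Q$ fixes no vertex. Being finitely generated, it contains a hyperbolic element. Any wall on the axis of this element is large.

Let $Y$ be a minimal finite convex subcomplex containing an edge dual to each $J_s$. Let $J$ be any other wall which crosses $Y$. If $J$ crosses some $J_s$, then it does so inside $Y$. By minimality, each side of $J$ must therefore contain one of the walls $J_s$ entirely. By (b), all walls crossing $Y$ are large.

The reflections in the walls crossed by an edge path which starts at $y$ and has labels $s_1,\dots,s_k$ generate the group $y\langle s_1,\dots,s_k\rangle y^{-1}$. Every label occurs in $Y$, so $W$ is generated by reflections in large walls. By (a), each such reflection $w$ centralizes an infinite subgroup of $Q$, and so $Q\cap wQw^{-1}$ is infinite.

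A theorem of Peterson and Thom \cite[Theorem 5.6]{PT} states that if a group $W$ is generated by elements $w$ for which $Q\cap wQw^{-1}$ is infinite, then $\bt1(W)\le\bt1(Q)$. Hence $\bt1(W)=0$.
\end{proof}

\section{Hyperbolic groups}\label{sec:hyp}

We will need the following two known facts.

\smallskip
(H1) A finitely generated free-by-cyclic group without Baumslag--Solitar subgroups is hyperbolic, even if the free kernel has infinite rank. Indeed, Linton \cite{Linton} proved that it is hyperbolic relative to finitely many mapping tori of finitely generated free groups. In the absence of Baumslag--Solitar subgroups these mapping tori are hyperbolic \cite{Mut}.

(H2) Let $P$ be a torsion-free one-ended hyperbolic group which is not a surface group. Then every automorphism of $P$ has a power which fixes a nontrivial conjugacy class. If the canonical JSJ splitting \cite{Bowditch} is nontrivial, one takes a generator of an edge group. Otherwise $P$ does not split over a cyclic group, and $\mathrm{Out}(P)$ is finite \cite{BF}.

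\begin{lem}\label{lem:surface}
Let $G<A$ be a hyperbolic group with \textup{(V)}, and let $P<G$ be a one-ended subgroup of type $FP$. Suppose that $P$ is normalized by an element $t\in G$, no nonzero power of which lies in $P$. Then $P$ is a closed surface group.
\end{lem}
\begin{proof}
Since $G$ does not contain $\Z^2$, no nonzero power of $t$ fixes a nontrivial conjugacy class of $P$.

We use induction on $\hd P$. By Propositions \ref{prop:exists} and \ref{prop:fibers}, $P$ has a finite index subgroup $P'=K\rtimes\Z$ with $K=P_1*\dots*P_r*F$. The fibers $P_i$ satisfy the hypotheses of the lemma and have smaller dimension, so they are closed surface groups. If $r=0$, then $P$ is hyperbolic by (H1), and it is a surface group by (H2).

Suppose that $r>0$. The normalizer $Q_i=P_i\rtimes\Z$ of $P_i$ in $P'$ contains no $\Z^2$. By Thurston's theorem it is the fundamental group of a closed hyperbolic $3$-manifold. We claim that every closed hyperbolic $3$-manifold group $Q<P'$ is conjugate into some $Q_i$.

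Let $V$ be the permutation module over $\F_2$ on the cosets of $Q$ in $P'$. Then $H_3(P';V)=H_3(Q;\F_2)\neq0$. By the Wang sequence, this group consists of the vectors in
$$
H_2(K;V)=\bigoplus_iH_2(P_i;V)
$$
which are fixed by $P'/K$. A nonzero component of such a vector is fixed by $Q_i/P_i$, so $H_3(Q_i;V)\ne0$ for some $i$. After conjugating $Q$, we get $H_3(Q\cap Q_i;\F_2)\ne0$. Hence $Q\cap Q_i$ has finite index in both $Q$ and $Q_i$. Then $Q\cap K$ is commensurable with $P_i$, and $qP_iq^{-1}\cap P_i\ne\{1\}$ for all $q\in Q$. Distinct conjugates of fibers intersect trivially, so $Q$ normalizes $P_i$. This proves the claim.

For the same reason no conjugate of $Q_i$ is properly contained in a conjugate of any $Q_j$. So these conjugates are exactly the maximal closed hyperbolic $3$-manifold subgroups of $P'$. A power of $t$ normalizes $P'$ and permutes the finitely many conjugacy classes of such subgroups. Thus $Q_1$ is normalized by an element $pt^k$ with $p\in P$ and $k\ne0$. By Mostow rigidity $\mathrm{Out}(Q_1)$ is finite. Hence a nonzero power of $t$ fixes the conjugacy classes in $P$ of the elements of $Q_1$, a contradiction.
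\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
By Agol's theorem \cite{Agol2}, $\Ga$ has a finite index subgroup $G$ which is of type $FP$ and embeds in some $A$.

Suppose that $\Ga$ is coherent. If $G$ is free, any epimorphism $G\to\Z$ gives the required decomposition. Otherwise we use that $G$ has (V), by Theorem \ref{thm:V}. Propositions \ref{prop:exists} and \ref{prop:fibers} provide a finite index subgroup $(P_1*\dots*P_r*F)\rtimes\Z$, whose fibers are surface groups by Lemma \ref{lem:surface}. This subgroup has cohomological dimension at most $3$.

Conversely, suppose that $\Ga$ has a finite index subgroup $K\rtimes\Z$ as in the theorem. We may assume that it contains $G$. Every subgroup of $K$ is a free product of free groups and surface groups, so it has $\bt2=0$. By Corollary \ref{cor:ext}, $G$ has (V). By Theorem \ref{thm:V}, $G$ and $\Ga$ are coherent.
\end{proof}

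\end{document}
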